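\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\mm}{\mathfrak m}
\newcommand{\AC}{\mathcal A}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CF}{\operatorname{CF}}

\begin{document}

\title{Hamiltonian diffeomorphisms without shortest paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the infimum which defines Hofer's norm is not always attained, on any closed symplectic manifold and on $\R^{2n}$ for $n\geq 2$. For $\R^{2n}$ and for closed rational manifolds of dimension at least four, the diffeomorphisms which cannot be reached even by a locally shortest path contain a $C^\infty$-open set which is dense for Hofer's metric and for the $C^0$-topology. The obstruction comes from comparing, at two different primes, the Floer complex of a small cluster of fixed points.
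\end{abstract}

\maketitle

\section{INTRODUCTION}

A basic question about any length metric is whether two points can be joined by a shortest path. For Hofer's metric on the group of Hamiltonian diffeomorphisms \cite{ho}, the answer is positive when the two points are close in a smooth topology. This is due to Bialy and Polterovich for $\R^{2n}$ \cite{bp}, and to Lalonde and McDuff for closed manifolds \cite{lm2,mc}. Diffeomorphisms with no shortest path to the identity were found by Lalonde and McDuff on the two-sphere \cite{lm1}, and by Ostrover on closed manifolds with $\pi_2=0$ \cite{os}. Both constructions depend on global features of the manifold. To our knowledge, the question has remained open for a general closed manifold, and for $\R^{2n}$, where the metric was first defined. Here we answer it in all dimensions $2n\geq4$, by modifying an arbitrary diffeomorphism near its fixed points.

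Let $(M,\om)$ be either a closed connected symplectic manifold of dimension $2n$ or the standard $\R^{2n}$. A {\bf Hamiltonian} is a smooth compactly supported function $H$ on $[0,1]\times M$. Its flow $\phi^t_H$ is defined by $i_{X_H}\om=-dH_t$, and we say that $H$ generates $\phi^1_H$. The length of $H$ and the Hofer norm of a Hamiltonian diffeomorphism $\phi$ are
$$
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt,\qquad \rho(\phi)=\inf\{\|H\| \mid \phi^1_H=\phi\}.
$$
We call $H$ {\bf minimal} if $\|H\|=\rho(\phi^1_H)$. We call it {\bf stable} if $\|H\|\leq\|H'\|$ for all $H'$ which generate $\phi^1_H$ and are sufficiently $C^\infty$-close to $H$. Minimal Hamiltonians are stable, and so are those which minimize length in their homotopy class. By a small perturbation of $\phi$ we mean a map $\phi\circ\phi^1_G$ with $G$ small in the uniform $C^\infty$-topology.

A closed manifold is {\bf rational} if $\om(\pi_2(M))$ is discrete. For any closed $M$, let $\hbar(M,\om)\in(0,\infty]$ be the supremum, over all compatible almost complex structures $J$, of the least area of a nonconstant $J$-holomorphic sphere.

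\begin{Theorem}\label{main}
Let $n\geq2$ and let $\phi_0$ be a Hamiltonian diffeomorphism of $M$.
\begin{enumerate}
\item[(a)] Suppose that $M$ is $\R^{2n}$, or is closed and rational. Then there are Hamiltonian diffeomorphisms $\phi$, arbitrarily close to $\phi_0$ in both Hofer's metric and the $C^0$-topology, such that neither $\phi$ nor any sufficiently small perturbation of $\phi$ is generated by a stable Hamiltonian.
\item[(b)] Suppose that $M$ is closed and $\rho(\phi_0)<\frac12\hbar(M,\om)$. Then the same holds with ``minimal'' in place of ``stable''.
\end{enumerate}
\end{Theorem}

Part (b) places no condition on the manifold, so it completes the results of \cite{lm1,os}.

\begin{Theorem}\label{closed}
Every closed symplectic manifold of positive dimension has a Hamiltonian diffeomorphism which is not joined to the identity by a shortest path.
\end{Theorem}

\begin{proof}
For $n\geq2$, apply Theorem \ref{main}(b) with $\phi_0=\id$. The sphere is covered by \cite{lm1} and the other surfaces by \cite[Theorem 1.3]{os}. These papers consider paths with nowhere vanishing velocity, which is no restriction by Lemma \ref{average} below.
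\end{proof}

In Euclidean space the examples occur at every scale. In particular, the $C^1$-neighborhood of the identity in which \cite{bp} finds shortest paths cannot be replaced by a $C^0$-neighborhood or by a Hofer ball.

\begin{Theorem}\label{ball}
For $n\geq2$, every ball in $\R^{2n}$ contains the support of a Hamiltonian diffeomorphism $\phi$ such that $\|H\|>\rho(\phi)$ for all Hamiltonians $H$ which generate $\phi$.
\end{Theorem}

\begin{proof}
Conjugate an example from Theorem \ref{main}(a) by a dilation and a translation. This multiplies all lengths by the same constant.
\end{proof}

\subsection{Shortest paths and Floer cycles}
A stable Hamiltonian attains its maximum, at all times, at one point $P$ around which the flow turns slowly \cite{bp,lm1,us}. Such a point is the leading term of a Floer cycle. This observation goes back to Oh \cite{oh} and to Kerman and Lalonde \cite{kl}. We follow the argument of Kerman \cite[Lemma 4.3]{ke}, who obtains the cycle over $\Z_2$, on aspherical manifolds, from a monotone homotopy.

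The point for us is that the same $P$ works over every field. We replace each fixed point which could play the role of $P$ by three fixed points $P_1,P_2,R$. In the model case their Floer differential is
$$
\p P_1=3R,\qquad \p P_2=2R,
$$
with $P_1$ lower than $P_2$. Over $\Z_2$ no cycle has leading term $P_1$, and over $\Z_3$ no cycle has leading term $P_2$. So no candidate for $P$ remains. The dependence of filtered Floer homology on the coefficients was exploited, for other purposes, by Kawamoto and Shelukhin \cite{ks}, and torsion at two primes is used to count fixed points in \cite{oai}.

A shortest path may lie in any homotopy class, so we must also allow for noncontractible Hamiltonian loops. We do this with a rank count at low energy, which needs neither semipositivity nor virtual techniques.

\subsection{What is not covered}
The cluster requires four dimensions, and we prove nothing about $\R^2$. On irrational manifolds we obtain density only in the Hofer ball of part (b). All paths in this paper are smooth.

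\subsection{Organization}
Section 2 derives the necessary conditions for stability in the form we need. Section 3 collects the required facts from Floer theory, and Section 4 uses them to attach a cycle to the maximum of a stable Hamiltonian. The cluster is built in Section 5. These results are combined in Section 6.

\section{STABLE PATHS AND THEIR MAXIMA}

We use two standard formulas. The path $\phi^t_H\circ\phi^t_K$ is generated by $H_t+K_t\circ(\phi^t_H)^{-1}$. For a family of Hamiltonians $H^\lambda$, the path $\lambda\mapsto\phi^1_{H^\lambda}$ is generated by
\begin{equation}\label{vary}
\int_0^1(\p_\lambda H^\lambda_t)\circ\phi^t_{H^\lambda}\circ(\phi^1_{H^\lambda})^{-1}\,dt .
\end{equation}

A {\bf fixed maximum} of $H$ is a point at which every $H_t$ attains its maximum, and fixed minima are defined in the same way. Let $Z(H)$ be the set of fixed maxima. A fixed point $x$ of $\phi$ is nondegenerate if $\det(\id-d\phi_x)\neq0$. We call it {\bf even} or {\bf odd} according as this determinant is positive or negative.

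The results of this section are essentially due to Bialy--Polterovich \cite{bp}, Ustilovsky \cite{us} and Lalonde--McDuff \cite{lm1}. We give proofs because we allow the velocity of a path to vanish, and make no assumption about the minima.

\begin{Lemma}\label{average}
Let $H$ be a stable Hamiltonian which generates $\phi\neq\id$. Then $H$ has a fixed maximum and a fixed minimum. Moreover, $\phi$ is generated by a stable Hamiltonian $\widetilde H$ with $\|\widetilde H\|=\|H\|$ such that, for every $t$,
\begin{enumerate}
\item[(i)] $\widetilde H_t$ is nonconstant and attains its maximum exactly on $Z(H)$;
\item[(ii)] the Hessian of $\widetilde H_t$ is negative definite at each point of $Z(H)$ which is a nondegenerate fixed point of $\phi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{vary}, the path $\lambda\mapsto\phi^1_{\lambda H}$ is generated by
$$
W_\lambda=\int_0^1H_t\circ\phi^t_{\lambda H}\circ(\phi^1_{\lambda H})^{-1}\,dt .
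$$
We have $W_\lambda(x)\leq\int_0^1\max H_t\,dt$. Equality means that the trajectory ending at $x$ passes through a maximum of $H_t$ at each time $t$. Such a trajectory is constant, so equality holds exactly for $x\in Z(H)$. The same applies to minima.

For small $\kappa>0$, set $\lambda(t)=1-\kappa+\kappa t$ and $\psi_t=\phi^1_{\lambda(t)H}\circ(\phi^1_{(1-\kappa)H})^{-1}$. The path $\psi_t\circ\phi^t_{(1-\kappa)H}$ runs from $\id$ to $\phi$ and is generated by
$$
\widetilde H_t=\kappa W_{\lambda(t)}+(1-\kappa)H_t\circ\psi_t^{-1}.
$$
This tends to $H$ in $C^\infty$ as $\kappa\to0$. Also $\|\widetilde H\|\leq\|H\|$, and the inequality is strict unless $H$ has both a fixed maximum and a fixed minimum. By stability it has both. These points are fixed by $\psi_t$, which gives (i) and $\|\widetilde H\|=\|H\|$. For small $\kappa$, it follows that $\widetilde H$ is stable too.

At $P\in Z(H)$ the Hessians of the $H_t$ are negative semidefinite. A null vector for the Hessian of $W_\lambda$ therefore gives a solution of the linearized flow of $\lambda H$ which lies in the kernel of the Hessian of $H_t$ for all $t$. This solution is constant, and so it is a fixed vector of $d\phi_P$. This proves (ii).
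\end{proof}

The following is a variant of a notion from \cite{ke}.

\begin{Definition}
A Hamiltonian $H$ is {\bf pinned at $P$} if $P$ is a fixed maximum of $H$, is a nondegenerate fixed point of $\phi^1_H$, and the path $d\phi^t_H$ on $T_PM$ has the same Conley--Zehnder index as the flow of a small negative definite quadratic form.
\end{Definition}

The parity of the index determines the sign of $\det(\id-d\phi_P)$, so such a point $P$ is even.

\begin{Proposition}\label{pinned}
Let $H$ be a stable Hamiltonian which generates $\phi$. Suppose that every point of $Z(H)$ is a nondegenerate fixed point of $\phi$. Then $\phi$ is generated by a Hamiltonian of the same length which is pinned at a point of $Z(H)$.
\end{Proposition}

\begin{proof}
Replace $H$ by the Hamiltonian $\widetilde H$ of Lemma \ref{average}. The set $Z(H)$ is finite and nonempty. In a Darboux chart centered at $P\in Z(H)$, write
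$$
H_t(y)=H_t(P)-\tfrac12\langle B_ty,y\rangle+O(|y|^3),\qquad B_t>0,
$$
and consider the linear problem
\begin{equation}\label{linear}
\om(\dot\xi,\cdot)=\lambda\langle B_t\xi,\cdot\rangle,\qquad \xi(0)=\xi(1).
\end{equation}
It has no nonzero solution for $\lambda=1$. If it has none for any $\lambda\in(0,1)$ either, then the index of the corresponding linear flow is independent of $\lambda\in(0,1]$, and letting $\lambda\to0$ shows that $H$ is pinned at $P$. So assume that at every $P\in Z(H)$ there is a solution $\xi\neq0$ with $0<\lambda<1$. We will contradict stability.

Set $a(t)=\xi(t)-\xi(0)$ and $m(t)=\frac12\lambda^2\langle B_t\xi,\xi\rangle-\frac12\om(\dot a,a)$. By \eqref{linear},
$$
c:=-\int_0^1m\,dt=\tfrac12\lambda(1-\lambda)\int_0^1\langle B_t\xi,\xi\rangle\,dt>0 .
$$
The function $b(t)=-ct-\int_0^tm$ vanishes at $t=0$ and $t=1$. Let $\chi$ be a cutoff function which equals one near $P$ and has small support. Let $\tau_t$ be the time-one map of the function
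$$
x\mapsto\chi(x)\big(-\eps\,\om(a(t),x)+\eps^2b(t)\big).
$$
Then $\tau_0=\tau_1=\id$, and near $P$ the map $\tau_t$ is translation by $\eps a(t)$. By \eqref{vary}, the Hamiltonian of $\tau_t\circ\phi^t_H$ is given near $P$, in the variable $y=x-\eps a(t)$, by
$$
H_t(y)-\eps\lambda\langle B_t\xi,y\rangle-\tfrac12\eps^2\om(\dot a,a)+\eps^2\dot b .
$$
Since $B_t>0$, its maximum near $P$ is
$$
H_t(P)+\eps^2(m+\dot b)+O(\eps^3)=H_t(P)-c\,\eps^2+O(\eps^3).
$$
Make this change at all points of $Z(H)$. By property (i), for small $\eps$ the new maximum is attained near $Z(H)$ and the minimum is unchanged. The new path has the same endpoints, is shorter, and converges to the old one as $\eps\to0$.
\end{proof}

\section{FLOER THEORY AT LOW ENERGY}

In this section and the next, $M$ is closed and Hamiltonians are $1$-periodic in time. Periodicity can be achieved by a reparameterization, which preserves length and the property of being pinned.

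We only count solutions whose energy is too small for bubbling, as in \cite{ch}. A number $\hbar>0$ is {\bf admissible} for a compact family of compatible almost complex structures if no member of the family has a nonconstant holomorphic sphere of area at most $\hbar$. By Gromov compactness, every compact family has an admissible number, which remains admissible after a small perturbation. If $M$ is rational, a number less than every positive element of $\om(\pi_2(M))$ is admissible for all families. Transversality is achieved by small domain-dependent perturbations of the almost complex structures \cite{fhs}, which we leave out of the notation. Signs are defined as in \cite{fh}.

For a field $\F$, let $\Lambda$ be the ring of series $\sum a_iT^{\lambda_i}$ with $a_i\in\F$, $\lambda_i\geq0$ and $\lambda_i\to\infty$. This is a valuation ring. Its maximal ideal $\mm$ consists of the series with no constant term.

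\subsection{The complex and its continuation maps}
Let $H$ be a Hamiltonian whose time-one map has only nondegenerate fixed points. Let $J$ be a loop of compatible structures for which $\hbar$ is admissible. Define $\CF(H,J)$ to be the free $\Lambda$-module on all $1$-periodic orbits of $H$, contractible or not. The map $\p$ counts the solutions of
\begin{equation}\label{floer}
\p_su+J(\p_tu-X_H(u))=0
\end{equation}
which have index one and energy $E(u)=\int|\p_su|^2<\hbar$, up to translation and with weight $\pm T^{E(u)}$. The input is the limit at $s=-\infty$. Then $\p^2\equiv0$ mod $T^\hbar$. Adding a function of $t$ to $H$ changes nothing.

Let $(H_s,J_s)$ be a homotopy with $\p_sH_s\leq0$ for which $\hbar$ is admissible. For a solution of the $s$-dependent version of \eqref{floer}, the drop in action is
\begin{equation}\label{energy}
E(u)=\int|\p_su|^2\,ds\,dt-\int(\p_sH_s)(t,u)\,ds\,dt .
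\end{equation}
Both terms are nonnegative. Counting the solutions of index zero with $E(u)<\hbar$, with weight $\pm T^{E(u)}$, gives a chain map mod $T^\hbar$. The following properties are standard.

\begin{enumerate}
\item[{\bf(F1)}] If $H_s$ does not depend on $s$, the continuation map is congruent to the identity mod $\mm$. In particular it is invertible.

\item[{\bf(F2)}] If $\|K-K'\|<D$, there are chain maps mod $T^\hbar$,
$$
\alpha\colon\CF(K,J)\to\CF(K',J),\qquad\beta\colon\CF(K',J)\to\CF(K,J),
$$
and a map $h$ with $\beta\alpha\equiv T^D\id+\p h+h\p$ mod $T^\hbar$. Indeed, after adding a function of $t$ to $K'$, we have $K\geq K'\geq K-c(t)$ with $\int_0^1c\,dt=D$, and we use monotone homotopies.

\item[{\bf(F3)}] Let $J$ be independent of $t$, and let $k$ be a function which is Morse--Smale for the metric $\om(\cdot,J\cdot)$. If $K$ is a sufficiently small positive multiple of $k$, then $\CF(K,J)$ is the weighted Morse complex
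$$
\p_0x=\sum_y n(x,y)\,T^{K(x)-K(y)}\,y ,
$$
where $n(x,y)$ is the signed number of negative gradient lines from $x$ to $y$. See \cite[Section 7]{hs} and \cite[Theorem 7.3]{sz}.

\item[{\bf(F4)}] Let $g_t$ be a loop of Hamiltonian diffeomorphisms with $g_0=\id$, generated by $G$. Set $(g^*H)_t=(H_t-G_t)\circ g_t$ and $J^g_t=(g_t)_*J_t$. Composition with $g_t$ identifies $\CF(g^*H,J)$ with $\CF(H,J^g)$; see \cite{se}. A number which is admissible for $J$ is admissible for $J^g$.
\end{enumerate}

\subsection{Essential fixed points}
We identify $1$-periodic orbits with their initial points.

\begin{Definition}
Let $0<\delta\leq\hbar$. A fixed point $x$ of $\phi^1_H$ is {\bf $\delta$-essential over $\F$} for $(H,J)$ if there is a $z\in\CF(H,J)$ with
$$
z\equiv x \mod\mm\qquad\text{and}\qquad\p z\equiv0\mod T^\delta .
$$
\end{Definition}

By {\bf(F1)}, this property is unchanged when $J$ is deformed through a family for which $\delta$ is admissible.

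\section{A CYCLE FOR PINNED HAMILTONIANS}

Fix a time-independent $J$ and a number $\hbar$ which is admissible for it.

\begin{Proposition}\label{cycle}
Let $F$ and $H$ generate the same diffeomorphism, let $H$ be pinned at $P$, and let $\F$ be a field. Let $\delta>0$ and assume one of the following:
\begin{enumerate}
\item[(a)] $\delta<\hbar$, and $\hbar$ is less than every positive element of $\om(\pi_2(M))$;
\item[(b)] $\|H\|+\|F\|+2\delta<\hbar$.
\end{enumerate}
Then there are nondegenerate Hamiltonians $F'$, arbitrarily $C^\infty$-close to $F$, such that $P$ is a fixed point of $\phi^1_{F'}$ and is $\delta$-essential over $\F$ for $(F',J)$.
\end{Proposition}

\begin{proof}
Subtract $H_t(P)$ from $H_t$, so that $H\leq0$. The loop $g_t=\phi^t_H\circ(\phi^t_F)^{-1}$ is generated by a Hamiltonian $G$ with $\|G\|\leq\|H\|+\|F\|$ and $g^*H=F$. Choose a Morse--Smale function $k\leq0$ whose only local maximum is $P$, with $k(P)=0$. Set $K=\eta k$, where $\eta>0$ is small.

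\medskip
\noindent{\bf Step 1. For small $\eta$, the point $P$ is $\delta$-essential for $(K,J^g)$.}

Let $C$ be the free $\Lambda$-module on the $m$ critical points of $k$. It carries the differential $\p_0$ of $\CF(K,J)$, described in {\bf(F3)}, and the differential $\p$ of $\CF(K,J^g)$. We have $\p_0^2=0$. We also have $\p_0P=0$, since $M$ is oriented and $P$ is the only local maximum.

Let $r$ be the rank of $\p_0$ and set $b=m-2r$. The matrix $\p_0$ is conjugate to the Morse differential over $\F$ by the diagonal matrix with entries $T^{K(x)}$. So it has a nonzero $r\times r$ minor of valuation at most $\nu:=m\|K\|$. Hence its $r$ nonzero elementary divisors have valuation at most $\nu$.

Choose $\hbar_1\leq\hbar$ which is admissible for a homotopy from $J$ to $J^g$. This number does not depend on $\eta$, so we may assume that $\nu<\hbar_1$. By {\bf(F1)} there is an automorphism $\Theta$ of $C$ with
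$$
\Theta\equiv\id\mod\mm,\qquad\p\Theta\equiv\Theta\p_0\mod T^{\hbar_1}.
$$
Put $\p$ in Smith normal form. That is, choose bases $e_i$ and $e_i'$ of $C$ with $\p e_i=T^{\lambda_i}e_i'$, where $\lambda_1\leq\dots\leq\lambda_m\leq\infty$. Comparison with $\p_0$ gives $\lambda_i\leq\nu$ for $i\leq r$, and $\lambda_{r+1}\geq\hbar_1$. We claim that
\begin{equation}\label{gap}
\lambda_{r+1}\geq\delta .
\end{equation}
In case (a) we can take $\hbar_1=\hbar$, and the claim follows.

In case (b), for small $\eta$ there is a $D$ with $\|K-g^*K\|<D<\hbar-2\delta$. By {\bf(F2)} and {\bf(F4)} we get maps $\alpha\colon(C,\p_0)\to(C,\p)$ and $\beta\colon(C,\p)\to(C,\p_0)$ as in {\bf(F2)}. The kernel of $\p_0$ is a direct summand of $C$, and it contains the saturation of the image of $\p_0$ as a summand of corank $b$. So there are $y_1,\dots,y_b\in\ker\p_0$ and a map $\pi\colon C\to\Lambda^b$ such that $\pi\p_0=0$ and $\pi y_j$ is the $j$-th standard basis vector. Set $z_j=\alpha y_j$ and $\pi'=\pi\beta$. Then
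$$
\p z_j\equiv0,\qquad\pi'\p\equiv0,\qquad\pi'z_j\equiv T^D\pi y_j\mod T^\hbar .
$$

Suppose that $\lambda_{r+1}<\delta$. For $i\leq r+1$, the congruences $\p^2e_i\equiv0$ and $\pi'\p e_i\equiv0$ show that $\p e_i'$ and $\pi'e_i'$ are divisible by $T^{\hbar-\delta}$. Since $2(r+1)+b>m$, there is a relation
$$
\sum_{i\leq r+1}a_ie_i+\sum_{i\leq r+1}a_i'e_i'+\sum_{j\leq b}c_jz_j=0
$$
whose coefficients lie in $\Lambda$ and do not all lie in $\mm$. Applying $\p$ shows that each $a_i$ is divisible by $T^{\hbar-2\delta}$. Applying $\pi'$ then shows that each $c_j$ is divisible by $T^{\hbar-2\delta-D}$. So all $a_i$ and $c_j$ lie in $\mm$. Since the $e_i'$ are part of a basis, the $a_i'$ lie in $\mm$ as well. This contradiction proves \eqref{gap}.

Now write $\Theta P=\sum v_ie_i$. Since $\p\Theta P\equiv0$ mod $T^{\hbar_1}$ and $\nu<\hbar_1$, we have $v_i\in\mm$ for $i\leq r$. Therefore $z=\sum_{i>r}v_ie_i$ is congruent to $P$ mod $\mm$. By \eqref{gap}, $\p z\equiv0$ mod $T^\delta$.

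\medskip
\noindent{\bf Step 2. Transporting the cycle.}

For small $\eta$, the Hamiltonian $H+2\eta k$ is pinned at $P$. Perturb it very slightly, away from $P$, to a nondegenerate Hamiltonian $H'$ which has no $1$-periodic orbit other than $P$ in common with $K$. We can keep $H'\leq K$, with equality only at $P$.

Consider a monotone linear homotopy from $K$ to $H'$, with the almost complex structure $J^g$. The only $s$-independent solution of the continuation equation is the constant map to $P$. All other solutions can be made regular by perturbing the almost complex structure, and by \eqref{energy} they have $E(u)>0$.

The constant solution has index zero, because both $K$ and $H'$ are pinned at $P$. Its linearized equation is the continuation equation on $T_PM$ for a monotone homotopy of quadratic Hamiltonians. A decaying solution $\xi$ of this linear equation has zero drop in action. By \eqref{energy} it satisfies $\p_s\xi=0$, and so it vanishes. Hence the constant solution is regular.

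It follows that the continuation map $\Phi\colon\CF(K,J^g)\to\CF(H',J^g)$ satisfies $\Phi P\equiv\pm P$ mod $\mm$. The element $\pm\Phi z$ shows that $P$ is $\delta$-essential for $(H',J^g)$. By {\bf(F4)}, it is $\delta$-essential for $(F',J)$, where $F'=g^*H'$. Finally, $F'\to F$ as $\eta\to0$.
\end{proof}

\section{A SPECIAL CLUSTER OF FIXED POINTS}

From now on $n\geq2$. Identify $\R^{2n}$ with $\C^n$, with complex structure $J_0$, and set
$$
Q=\tau\big(-|z_1|^2+|z_2|^2+\dots+|z_n|^2\big)
$$
for a small $\tau>0$. The flow of $Q$ is unitary, and the origin is an even fixed point of both $\phi^1_Q$ and $\phi^1_{-Q}$.

\subsection{The model}

\begin{Lemma}\label{model}
For small $\tau$ there is a Morse function $f$ on $\R^{2n}$ with the following properties.
\begin{enumerate}
\item[(i)] $f-Q$ is supported in the open unit ball, and the norm of the Hessian of $f$ is everywhere less than $2\pi$.
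\item[(ii)] The critical points of $f$ are three points $R,P_1,P_2$, of Morse indices $1,2,2$, and $f(R)<f(P_1)<f(P_2)$.
\item[(iii)] The Euclidean gradient of $f$ is Morse--Smale. The signed numbers $n_i$ of gradient lines between $P_i$ and $R$ satisfy $n_1=\pm3$ and $3\nmid n_2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use the elementary moves of Morse theory; see \cite[Sections 4, 7 and 8]{mi}. Each of them takes place near a compact union of discs and arcs. Start with $Q$, whose critical point has index two. Create a cancelling pair of critical points, of indices one and two, at a slightly negative level. For a suitable gradient-like field, the two points of index two have incidence numbers $(0,1)$ with the point $R$ of index one.

The regular level sets are connected, and $2\leq 2n-2$. So we may slide the higher of the two $2$-handles over the lower one, which adds or subtracts the incidence number of the lower to that of the higher. We may also interchange their heights. The sequence
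$$
(0,1)\to(1,1)\to(1,2)\to(3,2)
$$
then gives a function which equals $Q$ outside a compact set and satisfies (ii), where $P_1$ is the point with incidence number three. Replacing $f(x)$ by $\tau'L^{-2}f(Lx)$, with $L$ large and $\tau'$ small, gives (i). A small compactly supported perturbation of $f$ makes its Euclidean gradient Morse--Smale.

It remains to see that the conditions on $n_1$ and $n_2$ do not depend on the gradient-like field. For $c_0$ large, let $A_c=H_1(\{f\leq c\},\{f\leq-c_0\};\Z)$. If $f(P_1)<c<f(P_2)$, then $A_c=\Z/n_1\Z$. This group is $\Z/3\Z$ by construction, and it is unchanged by small perturbations of $f$. For large $c$ we have $A_c=\Z/(n_1\Z+n_2\Z)$, and this group vanishes because the sublevel sets are those of $Q$.
\end{proof}

Gradient lines between critical points of $f$ stay in the unit ball, since $|x|^2$ is strictly convex along the gradient lines of $Q$. Set $f_\eps(x)=\eps^2f(x/\eps)$, and keep the names $R,P_1,P_2$ for its critical points. As $\eps\to0$, the functions $f_\eps$ converge to $Q$ in $C^1$, with bounded second derivatives. By the bound on the Hessian, the fixed points of $\phi^1_{f_\eps}$ are exactly these three points. They are nondegenerate, with $P_1,P_2$ even and $R$ odd.

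\subsection{Inserting the model}
We first change the germ of a diffeomorphism at an even fixed point. A replacement lemma of the same kind appears in \cite[Lemma 2.3]{one}.

\begin{Lemma}\label{replace}
Let $x$ be an even fixed point of a Hamiltonian diffeomorphism $\phi$, and fix a Darboux chart centered at $x$ and a sign $\pm$. There is a Hamiltonian $G$ such that $\phi^1_G\circ\phi$ has the same fixed points as $\phi$ and equals $\phi^1_{\pm Q}$ near $x$. Moreover, $G$ vanishes to second order at $x$, and its support and $C^0$-norm can be taken arbitrarily small.
\end{Lemma}

\begin{proof}
The symplectic matrices $A$ with $\det(\id-A)>0$ form a connected set \cite[Section 3]{sz}. Join $\phi$ to its linear part by the germs $y\mapsto s^{-1}\phi(sy)$, and continue through this set. We obtain a smooth path $\sigma_s$, $s\in[0,1]$, of symplectic germs from $\phi$ to $\phi^1_{\pm Q}$. On a fixed small ball it satisfies
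$$
|\sigma_s(y)-y|\geq c|y|,\qquad|\sigma_s(y)|\leq C|y|,
$$
and it is generated by functions $k_s=O(|y|^2)$. Let $\chi$ be a cutoff function supported in the unit ball and equal to one near the origin. The Hamiltonian vector field of $\chi(y/r)k_s(y)$ is bounded by $C'|y|$, where $C'$ is independent of $r$. Choose $\Delta>0$ with $C(e^{C'\Delta}-1)<c$.

Suppose that $\psi$ has germ $\sigma_a$ at $x$. Let $\theta$ be the flow of $\chi(y/r)k_s(y)$ from time $a$ to a time $a'\leq a+\Delta$. Then $\theta\circ\psi$ has germ $\sigma_{a'}$. If $r$ is small, $y\neq0$, and $\psi(y)$ lies in the support of $\theta$, then
$$
|\theta(\psi(y))-\psi(y)|\leq C(e^{C'\Delta}-1)|y|<|\psi(y)-y| .
$$
So $\theta\circ\psi$ has the same fixed points as $\psi$. Finitely many such steps, each with a sufficiently small $r$, lead from $\sigma_0$ to $\sigma_1$.
\end{proof}

Now let $F_0$ be a $1$-periodic Hamiltonian. Suppose that we are given finitely many fixed points of $\phi^1_{F_0}$, each with a sign $\pm$, and disjoint closed Darboux balls $B$ around them, such that $\phi^1_{F_0}=\phi^1_{\pm Q}$ near $B$. For each ball, the maps
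$$
\gamma_t=\phi^t_{F_0}\circ(\phi^t_{\pm Q})^{-1}\colon B\to M
$$
form a smooth loop of symplectic embeddings. We call $\{(t,\gamma_t(y))\mid t\in S^1,\ y\in B\}$ the {\bf tube} of the fixed point. The tubes are disjoint. For small $\eps$, define $F_\eps$ to be $F_0$ outside the tubes and
$$
F_\eps=F_0\pm(f_\eps-Q)\circ\gamma_t^{-1}
$$
inside them. On $B$ the flow of $F_\eps$ is $\gamma_t\circ\phi^t_{\pm f_\eps}$, and elsewhere it is the flow of $F_0$. So each of the given fixed points is replaced by three. We call these a positive or a negative {\bf cluster}, according to the sign. The reversed Hamiltonian $-F_\eps(1-t,\cdot)$ generates the inverse diffeomorphism and has the same form, with all signs changed.

\begin{Proposition}\label{cluster}
Let $M$ be closed and let $J$ be a compatible almost complex structure. For every sufficiently small $\delta>0$ there is an $\eps_0>0$ with the following property. If $\eps<\eps_0$ and $F'$ is nondegenerate and sufficiently $C^\infty$-close to $F_\eps$, then in each positive cluster
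\begin{enumerate}
\item[(i)] the fixed point near $P_1$ is not $\delta$-essential over $\Z_2$ for $(F',J)$;
\item[(ii)] the fixed point near $P_2$ is not $\delta$-essential over $\Z_3$ for $(F',J)$.
\end{enumerate}
If $M=\R^{2n}$, the same holds in every sufficiently large flat torus containing the support of $F_0$, with $J=J_0$ and with all constants independent of the torus.
\end{Proposition}

\begin{proof}
Choose a loop $J^\flat$ of compatible structures which equals $(\gamma_t)_*J_0$ on the tubes and equals $J$ outside a small neighborhood of them. For small $\delta$, the number $\delta$ is admissible for a homotopy from $J$ to $J^\flat$. So it suffices to prove (i) and (ii) for $J^\flat$. Fix a positive cluster, and use the names $R,P_1,P_2$ also for the nearby fixed points of $\phi^1_{F'}$.

We first claim that, for $\delta$ and $\eps$ small and $F'$ close to $F_\eps$, every Floer trajectory of energy less than $\delta$ which ends at $R$ stays in the tube. This is the usual argument behind local Floer homology; compare \cite{gi}. If the claim fails, there are trajectories $u_j$ with $E(u_j)\to0$ which leave the tube, for Hamiltonian vector fields which are uniformly Lipschitz and converge uniformly to $X_{F_0}$. After a translation in $s$, the map $u_j$ lies in the tube for $s\geq0$ and meets its boundary at $s=0$. There is no bubbling, so a subsequence converges locally uniformly to an $s$-independent solution. This is a $1$-periodic orbit of $F_0$ which lies in the tube and meets its boundary. But the only $1$-periodic orbit of $F_0$ in the tube is its core. This proves the claim.

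In the coordinates $\gamma_t$, Floer's equation for $(F_\eps,J^\flat)$ becomes
$$
\p_su+J_0\p_tu+\nabla f_\eps(u)=0 .
$$
If $\xi\in W^{1,2}(\R\times S^1,\R^{2n})$ has mean zero on each circle, then
$$
\|\p_s\xi+J_0\p_t\xi\|_{L^2}\geq2\pi\|\xi\|_{L^2}.
$$
Apply this to $\xi=\p_tu$ and use Lemma \ref{model}(i). We find that all finite energy solutions in the tube are independent of $t$. By the same estimate, their linearized operators are invertible on functions of mean zero. So these solutions are the negative gradient lines of $f_\eps$, they are regular, and they are counted with their Morse signs, as in {\bf(F3)}. By compactness and the implicit function theorem, the counts persist for $F'$ close to $F_\eps$.

Let $b_i$ be the energy of the trajectories from $P_i$ to $R$. It is close to $\eps^2(f(P_i)-f(R))$, so for small $\eps$ we have $0<b_1<b_2<\delta$. Suppose that $z\in\CF(F',J^\flat)$ has coefficients $a_1,a_2$ at $P_1,P_2$. By the claim, the coefficient of $R$ in $\p z$ is
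$$
\pm n_1a_1T^{b_1}\pm n_2a_2T^{b_2}\mod T^\delta .
$$
Over $\Z_2$, the number $n_1$ is a unit. If $z\equiv P_1$ mod $\mm$, the coefficient above has valuation $b_1<\delta$. Over $\Z_3$, we have $n_1=0$ and $n_2$ is a unit. If $z\equiv P_2$ mod $\mm$, the coefficient has valuation $b_2<\delta$. This proves (i) and (ii).

On a torus every number is admissible. The compactness argument in the claim applies equally to a sequence of larger and larger flat tori, and the rest of the proof takes place in the tube. This gives the last statement.
\end{proof}

\section{PROOF OF THEOREM \ref{main}}

\subsection{Closed manifolds}
In case (a), fix any $J$ and a finite $\hbar$ less than every positive element of $\om(\pi_2(M))$. In case (b), fix $J$ and an admissible $\hbar>2\rho(\phi_0)$.

After a small perturbation, all fixed points of $\phi_0$ are nondegenerate. Apply Lemma \ref{replace}, with the sign $+$, at each even fixed point. The resulting map is as close to $\phi_0$ as we like, in Hofer's metric and in $C^0$. Let $F_0$ be a $1$-periodic Hamiltonian which generates it. In case (b) we choose $F_0$ with $2\|F_0\|<\hbar$.

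Choose $\delta<\hbar$ small enough for Proposition \ref{cluster}. In case (b), require also that $2\|F_0\|+2\delta<\hbar$. Then take $\eps$ small, and form $F_\eps$ with a positive cluster at every even fixed point. The map $\phi^1_{F_\eps}$ is again close to $\phi_0$.

Let $\phi$ be $\phi^1_{F_\eps}$ or a sufficiently small perturbation of it. It is generated by a $1$-periodic Hamiltonian $F$ which is $C^\infty$-close to $F_\eps$. All its fixed points are nondegenerate, and each even one is a point $P_1$ or $P_2$ of a positive cluster.

Suppose that $\phi$ is generated by a Hamiltonian $H$ which is stable in case (a), and minimal in case (b). By Proposition \ref{pinned}, we may assume that $H$ is pinned at a point $P$. This point is even. Let $\F=\Z_2$ if it is a point $P_1$, and let $\F=\Z_3$ if it is a point $P_2$. In case (b) we have $\|H\|\leq\|F\|$, and hence $\|H\|+\|F\|+2\delta<\hbar$. So in both cases Proposition \ref{cycle} applies. It gives Hamiltonians $F'$, arbitrarily close to $F$, for which $P$ is $\delta$-essential over $\F$. This contradicts Proposition \ref{cluster}.

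\subsection{Euclidean space}
Here there are always degenerate fixed points near infinity, and we exclude them by their action. The action of a fixed point $x$ of $\phi^1_H$ is
$$
\AC(x)=\int_0^1H_t(\phi^t_H(x))\,dt-\int_D\om ,
$$
where $D$ is a disc which spans the orbit. It depends only on $\phi^1_H$ and $x$ \cite[Chapter 5]{hz}. We may assume that $\phi_0\neq\id$. Then $a=\rho(\phi_0)/5$ is positive by \cite{ho}. All the maps below are so close to $\phi_0$ that their Hofer norms exceed $4a$.

Take a closed ball whose interior contains the support of a Hamiltonian generating $\phi_0$. After a generic small perturbation, the fixed points in this ball are nondegenerate. The fixed points outside it have small action, because the Hamiltonian is $C^1$-small along their orbits. So the fixed points with $|\AC|\geq a$ are nondegenerate and finite in number. At each even one, apply Lemma \ref{replace} with the sign of its action. This does not change any action. Choose $F_0$, $\delta$ and $F_\eps$ as before, where now $\delta$ and $\eps$ are small enough for Proposition \ref{cluster} to apply both to $F_\eps$ and to its reverse.

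Let $\phi=\phi^1_F$ with $F$ sufficiently $C^\infty$-close to $F_\eps$. Every fixed point of $\phi$ with $|\AC|>2a$ is nondegenerate. The even ones with $\AC>2a$ are points $P_1$ or $P_2$ of positive clusters. The even ones with $\AC<-2a$ are such points of negative clusters.

Suppose that a stable Hamiltonian $H$ generates $\phi$. By Lemma \ref{average}, it has a fixed maximum $P^+$ and a fixed minimum $P^-$. Their orbits are constant, so
$$
\AC(P^+)-\AC(P^-)=\|H\|>4a .
$$
Reversing $H$ and $F$ replaces $\phi$ by its inverse, changes the signs of the actions and of the clusters, and interchanges maxima and minima. So we may assume that $\AC(P^+)>2a$. All points of $Z(H)$ have this same action, and hence they are nondegenerate. By Proposition \ref{pinned}, we may assume that $H$ is pinned at a point $P$ with $\AC(P)>2a$. Being even, $P$ is a point $P_1$ or $P_2$ of a positive cluster.

Finally, regard $F$ and $H$ as Hamiltonians on a large flat torus which contains their supports. There they still generate the same diffeomorphism, and $H$ is still pinned at $P$. Since the torus has $\pi_2=0$, Proposition \ref{cycle}(a) applies. Once again it contradicts Proposition \ref{cluster}, and the proof of Theorem \ref{main} is complete. \qed

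\end{document}
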